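\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{An Obata theorem of fourth order in CR geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed Sasaki--Einstein manifold of sufficiently large dimension, every
contact form of constant fourth order $Q$-curvature is Einstein. No
assumption is made on its scalar curvature or its energy. The proof combines
a new integral identity of Jerison--Lee type with a strong maximum principle
for the fourth order CR covariant operator, which we prove on all closed
Sasaki--Einstein manifolds of dimension at least five. As an application we
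obtain a sharp second order Sobolev inequality. The analytic results need
only vanishing torsion and a lower Ricci bound.
\end{abstract}
\maketitle

\section{Introduction}

Obata \cite{O} proved that on a closed Einstein manifold every conformal
metric of constant scalar curvature is again Einstein. Fifty years later the
same statement was established for the fourth order $Q$-curvature.

\begin{theorem}[V\'etois \cite{V}]
Let $(\Sigma,g)$ be a closed Einstein manifold of dimension at least $3$ and
positive scalar curvature, not conformal to the round sphere. Then every
conformal metric of constant $Q$-curvature is a constant multiple of $g$.
\end{theorem}

The proof has two parts. A maximum principle of Gursky and Malchiodi
\cite{GM} shows that the conformal metric has positive scalar curvature.
This sign makes the integrand of an Obata type identity nonnegative. See
\cite{C,LW} for further developments.

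We study the corresponding question in CR geometry. Let $(M^{2n+1},\theta)$
be a closed connected pseudohermitian manifold with Reeb field $T$. We use
unitary frames, so that $d\theta=i\sum\theta^\alpha\wedge\theta^{\bar\alpha}$,
and subscripts denote Tanaka--Webster derivatives. Our standing assumption is
\begin{equation}\label{hyp}
n\ge2,\qquad \theta\text{ is torsion-free},\qquad
R_{\alpha\bar\beta}\ge(n+1)\delta_{\alpha\beta}.
\end{equation}
When equality holds, $M$ is called Sasaki--Einstein. Up to scaling these are
the Einstein pseudohermitian manifolds of \cite{W1} with positive curvature.
The model is $\mathbb S^{2n+1}$ with
$\theta_0=\frac i2(\bar\partial-\partial)|z|^2$. Its CR automorphisms pull
$\theta_0$ back to the forms $\phi\theta_0$ with
\begin{equation}\label{bubble}
\phi(z)=|\cosh t+(\sinh t)\,z\cdot\bar\zeta|^{-2},
\qquad t\ge0,\ \zeta\in\mathbb S^{2n+1}.
\end{equation}

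The CR version of Obata's theorem is due to Jerison and Lee \cite{JL} on the
sphere. Wang extended it to Einstein manifolds \cite{W1} and then to the
following form \cite[Theorem 7]{W2}, stated here in our normalization.

\begin{theorem}[Jerison--Lee, Wang]\label{JLW}
Assume \eqref{hyp}. Let $\phi>0$ be smooth, and suppose $v=\phi^{n/2}$ solves
\[
-\re v_{\alpha\bar\alpha}+\frac{n^2}4v=\frac{n^2}4v^{(n+2)/n}.
\]
Then either $\phi\equiv1$, or $(M,\theta)$ is CR isometric to
$(\mathbb S^{2n+1},\theta_0)$ and $\phi$ is of the form \eqref{bubble}.
\end{theorem}

The subcritical equation is treated in \cite{MOW}, and entire solutions on
the Heisenberg group are classified in \cite{Li}. These results all concern
equations of second order.

The CR covariant operator of fourth order was constructed by Gover and Graham
\cite{GG}. On a Sasaki--Einstein manifold it is
\begin{equation}\label{P}
P=\mathcal L^2+\frac14T^2,\qquad
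\mathcal Lu=-\re u_{\alpha\bar\alpha}+\Lambda u,\qquad
\Lambda=\frac{n^2-1}4,
\end{equation}
by a formula of Takeuchi \cite[Theorem 1.1]{T}, also found by Case and Gover.
Up to a normalizing constant, the fourth order $Q$-curvature of
$u^{2/(n-1)}\theta$ is $u^{-(n+3)/(n-1)}Pu$. Under \eqref{hyp} we take
\eqref{P} as the definition of $P$. On the sphere, Frank and Lieb \cite{FL}
found the minimizers of the associated Sobolev quotient. Their method uses
the automorphism group and explicit kernels, neither of which is available on
a general $M$. Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ with the following property. Assume
\eqref{hyp} and $n\ge n_0$. Let $u$ be a smooth positive solution of
\begin{equation}\label{eq}
Pu=\Lambda^2u^{(n+3)/(n-1)}.
\end{equation}
Then either $u\equiv1$, or $(M,\theta)$ is CR isometric to
$(\mathbb S^{2n+1},\theta_0)$ and $u=\phi^{(n-1)/2}$ with $\phi$ as in
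\eqref{bubble}.
\end{theorem}

\begin{corollary}\label{obata}
Let $(M^{2n+1},\theta)$ be a closed Sasaki--Einstein manifold, $n\ge n_0$.
If $\phi\theta$ has constant fourth order $Q$-curvature, then it is Einstein.
Moreover $\phi$ is constant, unless $M$ is the standard sphere and $\phi$ is
a multiple of \eqref{bubble}.
\end{corollary}

\begin{corollary}\label{sobolev}
Assume \eqref{hyp} and $n\ge n_0$, and let $q=2(n+1)/(n-1)$. Then
\[
\frac1{|M|}\int_M\Big((\mathcal Lu)^2-\frac14(Tu)^2\Big)
\ge\Lambda^2\Big(\frac1{|M|}\int_M|u|^q\Big)^{2/q}
\]
for all smooth real $u$. Unless $M$ is the standard sphere, equality holds
only for constants.
\end{corollary}

The constant $n_0$ is effective but large, and we do not compute it. We
expect these statements to hold for all $n\ge2$, but we do not prove this.

The new difficulty, compared with \cite{V}, is that the $Q$-curvature
contains a double divergence of the torsion. This term has the same order as
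the sublaplacian of the scalar curvature and has no sign. So the argument of
\cite{GM} is not available, and we do not know in advance that the scalar
curvature is positive. Our substitute has no restriction on $n$.

\begin{theorem}\label{mp}
Assume \eqref{hyp}. If $u$ is smooth and $Pu\ge0$, then $\mathcal Lu\ge0$.
Consequently $u>0$ or $u\equiv0$.
\end{theorem}

This gives only a lower bound for the scalar curvature in terms of the
gradient of the conformal factor. We therefore build an identity whose
weights change across a level set of the scalar curvature. It also contains
an additional divergence which controls the torsion term.

Theorem \ref{mp} is proved in Section 2 and the identity in Section 3. In
Section 4 we show that its integrand is positive for large $n$, and deduce
Theorem \ref{main} and the corollaries. The pointwise computations are in the
Appendix.

\section{The maximum principle}

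Put $\kappa=(n-1)/2$, so that $\Lambda=\kappa(\kappa+1)$. Let
\[
\Box v=v_{\bar\alpha\alpha},\qquad \overline\Box v=v_{\alpha\bar\alpha},
\qquad L_\pm=\mathcal L\pm\frac i2T .
\]
We have $\overline\Box-\Box=inT$. As the torsion vanishes, all these
operators commute, and $P=L_-L_+$. The Laplacian of the metric
$g_\theta=\frac12d\theta(\cdot,J\cdot)+\theta^2$ is a combination of
$\Box+\overline\Box$ and $T^2$. Since $\Box,\overline\Box\le0$, its
eigenspaces are spanned by functions $Y$ with
\begin{equation}\label{spec}
\Box Y=-k(j+n)Y,\qquad \overline\Box Y=-j(k+n)Y,\qquad TY=i(j-k)Y
\end{equation}
for unique real numbers $j,k\ge0$. Conjugation exchanges $j$ and $k$. Also
\[
L_-Y=(j+\kappa)(k+\kappa+1)Y,\qquad L_+Y=(j+\kappa+1)(k+\kappa)Y,
\]
so $L_\pm$ have bounded inverses on $L^2$.

We use the K\"ahler cone $(0,\infty)\times M$ with K\"ahler form
$i\partial\bar\partial r^2$; see \cite{BG}. Assumption \eqref{hyp} says that
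$Ric(g_\theta)\ge2n$, or equivalently that the cone has nonnegative Ricci
curvature. The field $\xi=\frac12(r\partial_r-iT)$ is holomorphic, has length
$r$, satisfies $\nabla_l\xi^m=\delta_l^m$, and annihilates the curvature
tensor. The complex Laplacian $\Delta=\nabla_l\nabla_{\bar l}$ of the cone is
given by
\[
r^2\Delta=\xi\bar\xi+\frac n2(\xi+\bar\xi)+\frac12(\Box+\overline\Box).
\]
The extension operators below are cone versions of Geller's operators on the
ball \cite{Ge}.

\begin{proof}[Proof of Theorem \ref{mp}]
Since $\mathcal Lu=\re L_-^{-1}Pu$, we must show that $\re L_-^{-1}f\ge0$
when $f\ge0$. By approximation we may assume that $f>0$ and that $f=\sum Y$
is a finite sum of functions as in \eqref{spec}. For $0<r<1$ define
\begin{align*}
H&=\sum\frac{\gamma_{jk}}{j+\kappa}\,r^{j+k}\,
{}_2F_1(j+\kappa,k+\kappa+1;j+k+n+1;r^2)\,Y,\\
H_0=(\xi+\kappa)H&=\sum\gamma_{jk}\,r^{j+k}\,
{}_2F_1(j+\kappa+1,k+\kappa+1;j+k+n+1;r^2)\,Y,
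\end{align*}
where
\[
\gamma_{jk}=\frac{\Gamma(j+\kappa+1)\Gamma(k+\kappa+1)}{\Gamma(j+k+n+1)}.
\]
By the symmetry in $j$ and $k$, $H_0$ is real. Gauss's formulas for
${}_2F_1$ at $1$ give, as $r\to1$,
\[
H\to L_-^{-1}f,\qquad H_0=-f\log(1-r^2)+O(1).
\]
Let $\eta=\partial H$ on the cone. Its horizontal part stays bounded as
$r\to1$, and $\eta(\xi)=H_0-\kappa H$. Hence $|\eta|=-f\log(1-r^2)+O(1)$. As
$r\to0$ we have $H_0=O(1)$ and $|\eta|=O(r^{-1})$.

The hypergeometric equation says
\begin{equation}\label{ext}
\Delta H=(\xi+\kappa)(\bar\xi+\kappa+1)H.
\end{equation}
The coefficients of this equation are complex, but one holomorphic derivative
makes them real. Let
\[
\mathcal A=\Delta-(\xi+\kappa+1)(\bar\xi+\kappa+1).
\]
This is a real operator, elliptic for $r<1$, with negative zeroth order
coefficient. From $\Delta\xi=(\xi+1)\Delta$ we get $\mathcal AH_0=0$. Next,
\[
\partial(\xi H)=\nabla_\xi\eta+\eta,\qquad
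\partial(\bar\xi H)=\nabla_{\bar\xi}\eta,\qquad
[\nabla_\xi,\nabla_{\bar\xi}]=0.
\]
So \eqref{ext} and the Ricci identity give
\[
\tfrac12(\nabla_l\nabla_{\bar l}+\nabla_{\bar l}\nabla_l)\eta
-(\nabla_\xi+\kappa+1)(\nabla_{\bar\xi}+\kappa+1)\eta=\tfrac12Ric(\eta).
\]
By Kato's inequality, $\mathcal A|\eta|\ge0$ wherever $\eta\ne0$. Finally,
\[
\mathcal Ar^{-2}=(1-n)r^{-4}-\kappa^2r^{-2}<0 .
\]

For $\eps>0$ the function $w=|\eta|-(1+\eps)H_0-\eps r^{-2}$ tends to
$-\infty$ as $r\to0$ and as $r\to1$. It has no positive maximum where
$\eta\neq0$, since $\mathcal Aw>0$ there. A positive maximum at a zero of
$\eta$ would also be one for $w-|\eta|$, which is excluded in the same way.
Thus $w\le0$, and letting $\eps\to0$ gives $|\eta|\le H_0$. Therefore
\[
\kappa\re H=H_0-\re\eta(\xi)\ge H_0-r|\eta|\ge0 .
\]
Letting $r\to1$ proves $\re L_-^{-1}f\ge0$. The last assertion is the strong
maximum principle for $\mathcal L$.
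\end{proof}

\section{A Jerison--Lee identity of fourth order}

Let $u=\phi^\kappa$ be a positive solution of \eqref{eq}, and put
$f=\log\phi$. From now on $\partial v=(v_\alpha)$ is the horizontal
$(1,0)$-derivative on $M$. For $(1,0)$-forms we write
$\langle Y,Y'\rangle=Y_\alpha\overline{Y'_\alpha}$ and
$Y\cdot Y'=\re\langle Y,Y'\rangle$.

We adapt the quantities of \cite{JL,W1} to nonconstant scalar curvature. Set
\begin{gather*}
a=\partial f,\qquad g=2-\tfrac2n\Box f=K+i\Phi,\qquad W=|g|,\\
\rho=K-1-|a|^2,\qquad y=\bar ga,\\
D_{\alpha\beta}=f_{\alpha\beta}-f_\alpha f_\beta,\qquad
E_{\alpha\bar\beta}=f_{\alpha\bar\beta}
-\big(1-\tfrac{\bar g}2\big)\delta_{\alpha\beta},\\
d_\alpha=D_{\alpha\beta}f_{\bar\beta},\qquad
e_\alpha=E_{\alpha\bar\beta}f_\beta,\\
X=\partial\rho-\rho a,\qquad U=i\partial\Phi+\tfrac12y+d-e .
\end{gather*}
Here $K$ and $\Phi=Tf$ are real, and $E$ is Hermitian and trace-free. The
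scalar curvature of $\phi\theta$ is $n(n+1)\rho/\phi$ when $\theta$ is
Einstein. In that case $D$ and $E$ are multiples of its torsion and its
trace-free Ricci tensor. We abbreviate
\begin{gather*}
A=X+d+e,\qquad B=U+e-d,\qquad V=n^2X+U,\\
\mathcal R=R_{\alpha\bar\beta}f_{\bar\alpha}f_\beta-(n+1)|a|^2\ge0,\qquad
\Sigma=|E|^2+|D|^2+\mathcal R,\\
S=(n+1)|E|^2+(n-1)(|D|^2+\mathcal R),\\
F=c_n(\rho^2-\phi^2),\qquad c_n=\tfrac14n(n-1)(n+1)^2 .
\end{gather*}
Finally let
\[
\delta Y=Y_{\alpha,\bar\alpha}+(n-1)\langle Y,a\rangle,\qquad
\hat\partial\chi=\partial\chi-\chi a .
\]
We write $I\sim0$ if $\int_M\phi^{n-2}I=0$. By the divergence theorem, every
complex Lipschitz function $\chi$ satisfies
\begin{equation}\label{ibp}
\re(\chi\,\delta Y)+Y\cdot\hat\partial\bar\chi\sim0 .
\end{equation}

The following formulas are proved in the Appendix.

\begin{lemma}\label{formulas}
We have
\begin{align}
\partial K&=A+\tfrac12y,\qquad i\partial\Phi=B-\tfrac12y,\label{dK}\\
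\delta a&=n\big(\tfrac g2-\rho\big)-|a|^2,\label{da}\\
\delta e&=|E|^2-\tfrac{n-1}2\langle a,X+U\rangle,\label{de}\\
\delta d&=|D|^2+\mathcal R
+\big\langle\tfrac{n+2}2U-\tfrac n2X-d,\,a\big\rangle,\label{dd}\\
\im\delta(X+U)&=0,\label{im}\\
L_+u&=\tfrac\kappa2\big(g+(n-1)\rho\big)u,\label{Lu}\\
\re\delta V&=F-S.\label{Q}
\end{align}
\end{lemma}

Only \eqref{Q} uses the equation. From \eqref{dK} we get
\begin{equation}\label{dg}
\partial g=A+B,\qquad \partial\bar g=A-B+y .
\end{equation}
Theorem \ref{mp} and \eqref{Lu} give $K+(n-1)\rho\ge0$. Together with
$K=1+\rho+|a|^2$ this yields
\begin{equation}\label{sign}
K>0,\qquad -\frac K{n-1}\le\rho\le K,\qquad |a|^2\le\frac n{n-1}K .
\end{equation}
In particular $W$ is smooth and positive. By \eqref{dK},
\begin{equation}\label{dW}
\partial W=N+\tfrac12Wa,\qquad
N:=\frac{KA-i\Phi B}W=\frac{KX+N_0}W,
\end{equation}
where $N_0=K(d+e)-i\Phi B$.

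The next identity supplies a term $W|U|^2$. It will absorb the contribution
of $U$ to \eqref{Q}. Powers of $|g|$ were used as weights, for a different
purpose, by Flynn and V\'etois \cite{FV}.

\begin{lemma}\label{torsion}
We have $\mathcal T\sim0$, where
\[
\mathcal T=(X+U)\cdot(WB+i\Phi N)
-\frac1{n-1}\Big[KW|E|^2+e\cdot(WA+KN)\Big].
\]
\end{lemma}

\begin{proof}
By \eqref{dK} and \eqref{dW},
\[
\hat\partial(i\Phi W)=WB+i\Phi N-\tfrac12KWa,\qquad
\hat\partial(KW)=WA+KN-\tfrac i2\Phi Wa .
\]
Also $e\cdot ia=0$, because $E$ is Hermitian. Apply \eqref{ibp} to the pairs
$(Y,\chi)=(X+U,-i\Phi W)$ and $(e,KW)$. Using \eqref{im} and \eqref{de} we get
\begin{gather*}
(X+U)\cdot(WB+i\Phi N)-\tfrac12KW\,a\cdot(X+U)\sim0,\\
KW|E|^2+e\cdot(WA+KN)-\tfrac{n-1}2KW\,a\cdot(X+U)\sim0 .
\end{gather*}
Now eliminate the last terms.
\end{proof}

Put $s=\rho-\phi$ and $s_+=\max(s,0)$. Our goal is to prove $s=0$. Since
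$\partial s=X+sa$, we have $X=0$ almost everywhere on $\{s=0\}$. Let
$\lambda,\mu,\tau$ be functions which are constant on $\{s>0\}$ and constant
on $\{s\le0\}$. With $p=\frac12(n-1)(n+2)$ define
\begin{gather*}
\omega=\lambda W+\mu|s|,\qquad \nu=p\phi+n^2s_+,\qquad
\nu'=(3p+1)\phi+n^2s_+,\\
b=\frac{2c_n}n+\frac{n^2}2=(n+1)p+\frac12=\frac{n^3+2n^2-n-1}2,\\
\mathcal J=\nu\big[K\Sigma+e\cdot(A+B)+d\cdot(A-B)\big]+\nu'(X+U)\cdot B .
\end{gather*}
The functions $s\omega$, $\tau s^2$, $\nu$ and $\nu'$ are Lipschitz.

\begin{proposition}\label{identity}
We have $\mathcal M+R_1+\dots+R_9\sim0$, where
\begin{align*}
\mathcal M={}&\tfrac12W^2S+\mathcal J+n^2(\lambda W+2\mu|s|)|X|^2
+c_ns^2(\rho+\phi)\omega+\tfrac12n\tau s^2W^2,\\
R_1={}&-(\rho K+s\omega)S,\\
R_2={}&\rho\,V\cdot A,\\
R_3={}&-\big(U+n^2\mathbf 1_{\{s\le0\}}X\big)\cdot N_0,\\
R_4={}&(F/n+\tau s^2)\,a\cdot(A+B),\\
R_5={}&s\,y\cdot\big((b+2\tau)X+\tfrac12U\big)+s_+\,y\cdot(n^2U-n^3X),\\
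R_6={}&(\lambda W+2\mu|s|)\,U\cdot X,\\
R_7={}&\lambda s\,V\cdot N,\\
R_8={}&s\big(\tfrac12\lambda W+\mu|s|\big)\,V\cdot a,\\
R_9={}&-n\tau s^2\rho K .
\end{align*}
\end{proposition}

\begin{proof}
We add three identities. First take $Y=V$ and
$\chi=\rho K-\frac12W^2+s\omega$ in \eqref{ibp}. By \eqref{Q},
\begin{equation}\label{I1}
\chi(F-S)+V\cdot\hat\partial\chi\sim0 .
\end{equation}
By \eqref{dK} and \eqref{dW},
\[
\hat\partial\chi=\rho A+\tfrac12\rho y-N_0+(\lambda W+2\mu|s|)X+\lambda sN
+s\big(\tfrac12\lambda W+\mu|s|\big)a .
\]

Next let $H=F/n+\tau s^2$, so that
$\partial H=2Ha+(2c_n\rho/n+2\tau s)X$. The pair $(a,H\bar g)$ gives, by
\eqref{da} and \eqref{dg},
\begin{equation}\label{I2}
H\Big[n\big(\tfrac12W^2-\rho K\big)+a\cdot(A+B)\Big]
+\Big(\frac{2c_n}n\rho+2\tau s\Big)X\cdot y\sim0 .
\end{equation}

The third identity is a weighted form of the one in \cite{JL}. Write
$X_+=\mathbf 1_{\{s>0\}}X$. Then
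$\hat\partial\nu=\hat\partial\nu'=n^2X_+$. The pairs $(e,\nu\bar g)$,
$(d,\nu g)$ and $(X+U,-i\nu'\Phi)$ give
\begin{gather*}
\nu\big[K|E|^2+e\cdot(A+B)-\tfrac{n-1}2(X+U)\cdot y\big]
+n^2X_+\cdot\bar ge\sim0,\\
\nu\big[K(|D|^2+\mathcal R)+d\cdot(A-B)
+\big(\tfrac{n+2}2U-\tfrac n2X\big)\cdot y\big]+n^2X_+\cdot gd\sim0,\\
\nu'(X+U)\cdot\big(B-\tfrac12y\big)-n^2X_+\cdot i\Phi U\sim0 .
\end{gather*}
Since $\bar ge+gd-i\Phi U=N_0$, their sum is
\begin{equation}\label{I3}
\mathcal J-\phi\,y\cdot\big(bX+\tfrac12U\big)+s_+\,y\cdot(n^2U-n^3X)
+n^2X_+\cdot N_0\sim0 .
\end{equation}

Add \eqref{I1}, \eqref{I2} and \eqref{I3}. The terms
$F(\rho K-\frac12W^2)$ cancel. The terms containing $\rho y$ combine to
$\rho\,y\cdot(bX+\frac12U)$. Since $sF=c_ns^2(\rho+\phi)$, the result follows.
\end{proof}

\section{Proof of the main theorem}

Let $0<\eps<1$. In Proposition \ref{identity} we choose
\[
(\lambda,\mu,\tau)=
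\begin{cases}
(\eps^{-1},\ \eps^{-3},\ n^3/4)&\text{on }\{s>0\},\\
(\eps^{-2}n,\ \eps^{-6}n^2,\ \eps^{-7}n^3)&\text{on }\{s\le0\}.
\end{cases}
\]
Put $\sigma=\max(\rho,\phi)=\phi+s_+$ and
\[
\mathcal P=(nW^2+n^2\sigma K)\Sigma+(\eps nW+n^2\sigma)|U|^2
+n^2\omega|X|^2+s^2(n\tau W^2+n^4\sigma\omega).
\]
Below $c,C$ are positive absolute constants, and $C_\eps$ depends only on
$\eps$. None of them depends on $n$, $M$ or $u$.

\begin{proposition}\label{positive}
If $n$ exceeds an absolute constant, then at every point
\[
\mathcal M+\eps n\mathcal T+R_1+\dots+R_9
\ge\big(c-C\sqrt\eps-C_\eps n^{-1/2}\big)\mathcal P .
\]
\end{proposition}

\begin{proof}
Call a term \emph{negligible} if it is at least
$-(C\sqrt\eps+C_\eps n^{-1/2})\mathcal P$. Put $h=|X|+|U|+|d|+|e|$. From the
definitions and \eqref{sign},
\begin{gather*}
|A|,|B|\le h,\qquad |N|\le2h,\qquad |N_0|\le2Wh,\qquad |V|\le n^2|X|+h,\\
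|a|\le\sqrt{2W},\qquad |y|\le\sqrt2\,W^{3/2},\qquad
|d|^2+|e|^2\le\frac n{n-1}K\Sigma .
\end{gather*}

We begin with $\mathcal J$. We have $\frac12n^2\sigma\le\nu\le n^2\sigma$,
and $k=\nu'/\nu$ lies in $[1,3+1/p]$. The part of $\mathcal J/\nu$ not
involving $X$ is
\[
K\Sigma+2|d|^2+2|e|^2+(1+k)\,U\cdot(e-d)+k|U|^2 .
\]
For $1\le k\le3$ we have $(1+k)^2<6k$. Hence the form
\[
3|d|^2+3|e|^2+(1+k)\,U\cdot(e-d)+k|U|^2
\]
is uniformly positive definite for such $k$. This persists under small
changes of the coefficients. So for large $n$,
\begin{equation}\label{Jest}
\mathcal J\ge cn^2\sigma\big(K\Sigma+|U|^2\big)-Cn^2\sigma|X|^2 .
\end{equation}
Next, $WB+i\Phi N=(W+\Phi^2/W)B+i(\Phi K/W)A$. Thus the only term of
$\mathcal T$ quadratic in $U$ is $(W+\Phi^2/W)|U|^2$, and
\begin{equation}\label{Test}
\mathcal T\ge\tfrac12W|U|^2-CW|X|^2-CW^2\Sigma .
\end{equation}

We also claim
\begin{equation}\label{zero}
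c_ns^2(\rho+\phi)\omega\ge\tfrac12c_ns^2\sigma\omega-C\eps\,n\tau s^2W^2 .
\end{equation}
This is clear if $\rho\ge-\phi/2$. Otherwise $\sigma=\phi$, and \eqref{sign}
gives $|\rho|\le2W/n$. Then $|s|\le3|\rho|\le6W/n$, so
$\omega\le7\eps^{-6}nW$. Hence $c_n|\rho|\omega\le C\eps^{-6}n^4W^2$, which
proves \eqref{zero}.

Since $S\ge(n-1)\Sigma$ and $\omega\ge W$, the estimates
\eqref{Jest}--\eqref{zero} give
\[
\mathcal M+\eps n\mathcal T\ge(c-C\eps)\mathcal P+R_0,\qquad
R_0=-Cn^2\sigma|X|^2 .
\]
It remains to show that $R_0,\dots,R_9$ are negligible. In each case below we
list quantities bounded by a multiple of $\mathcal P$. Each error is compared
with one of them, or with the geometric mean of two.

\medskip\noindent\emph{Case 1: $s>0$.}
Here $s\le\rho=\sigma\le K\le W$ and $\omega\le C_\eps W$. The following are
at most $C\mathcal P$:
\begin{gather*}
\text{(a)}\ n^2\sigma h^2,\qquad
\text{(b)}\ \eps nWh^2,\qquad
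\text{(c)}\ n^2(\eps^{-1}\sigma+\eps^{-3}s)|X|^2,\\
\text{(d)}\ n^4s^2W^2,\qquad
\text{(e)}\ \eps^{-1}n^4s^2\sigma W,\qquad
\text{(f)}\ n^{3/2}\sigma W\Sigma .
\end{gather*}
For (f) we used $nW^2+n^2\sigma^2\ge2n^{3/2}\sigma W$. The choice
$\tau=n^3/4$ makes $|b+2\tau-n^3|\le n^2$, which is needed for $R_5$. We have
\begin{align*}
|R_0|&\le Cn^2\sigma|X|^2&&\text{(c)},\\
|R_1|&\le C_\eps n\sigma W\Sigma&&\text{(f)},\\
|R_2|&\le n^2\sigma|X|h+\sigma h^2&&\text{(a), (c)},\\
|R_3|+|R_6|&\le C_\eps Wh^2&&\text{(b)},\\
|R_4|&\le Cn^3s\sigma W^{1/2}h&&\text{(a), (e)},\\
|R_5|+|R_8|&\le C_\eps n^2sW^{3/2}h&&\text{(b), (d)},\\
|R_7|&\le2\eps^{-1}s\,(n^2|X|h+h^2)&&\text{(a), (c)},\\
|R_9|&\le n^4s^2\sigma W&&\text{(e)}.
\end{align*}
Comparison with the indicated quantities shows that all of these are
negligible.

\medskip\noindent\emph{Case 2: $s\le0$.}
Here $\sigma=\phi$. Put $z=-s$ and $m=\phi+z$. By \eqref{sign},
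\[
|\rho|\le m,\qquad m\le2\phi+\frac{2W}n,\qquad m\le W+2z,\qquad
|F|\le Cn^4zm .
\]
In particular $\omega\ge nm$. The following are at most $C\mathcal P$:
\begin{gather*}
\text{(a)}\ \eps n^2mh^2,\qquad
\text{(b)}\ \eps nWh^2,\\
\text{(c)}\ n^2\omega|X|^2=(\eps^{-2}n^3W+\eps^{-6}n^4z)|X|^2,
\quad\text{hence also } n^3m|X|^2,\\
\text{(d)}\ n^4z^2W^2,\qquad
\text{(e)}\ n^5z^2mW .
\end{gather*}
For (a) and (e) we used $m\le2\phi+2W/n$. Since
$\omega\le C_\eps(nW+n^2m)$, the quantities
\[
\text{(f)}\ \omega h^2,\qquad \text{(g)}\ n^3z^2\omega W
\]
are at most $C_\eps\mathcal P$. First,
$R_1\ge-Cn\phi K\Sigma\ge-C\mathcal P/n$. For the other terms,
\begin{align*}
|R_0|&\le Cn^2m|X|^2&&\text{(c)},\\
|R_2|&\le n^2m|X|h+mh^2&&\text{(a), (c)},\\
|R_3|&\le2n^2W|X|h+2Wh^2&&\text{(b), (c)},\\
|R_4|&\le C_\eps n^3zmW^{1/2}h&&\text{(a), (e)},\\
|R_5|&\le C_\eps zW^{3/2}(n^3|X|+h)&&\text{(b), (c), (d)},\\
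|R_6|&\le2\omega|X|h&&\text{(c), (f)},\\
|R_7|&\le2\eps^{-2}nz\,(n^2|X|h+h^2)&&\text{(a), (c)},\\
|R_8|&\le Cz\omega W^{1/2}(n^2|X|+h)&&\text{(c), (f), (g)},\\
-R_9&\le\eps^{-7}n^4z^2mW&&\text{(e)}.
\end{align*}
The first terms in the bounds for $R_3$ and $R_7$ are at most
$C\sqrt\eps\,\mathcal P$. All the remaining terms are at most
$C_\eps n^{-1/2}\mathcal P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
With the constants of Proposition \ref{positive}, fix $\eps$ so that
$C\sqrt\eps\le c/3$. Then fix $n_0$ so large that the proposition applies and
$C_\eps n_0^{-1/2}\le c/3$. For $n\ge n_0$, Lemma \ref{torsion} and
Proposition \ref{identity} give
\[
\int_M\phi^{n-2}\mathcal P\le0 .
\]
Since $\mathcal P\ge s^2W^2$ and $W>0$, we conclude that $\rho=\phi$. For
$v=\phi^{n/2}$ we compute
\[
-\re v_{\alpha\bar\alpha}+\frac{n^2}4v
=\frac{n^2}4\big(K-1-|a|^2\big)v=\frac{n^2}4\rho v=\frac{n^2}4v^{(n+2)/n}.
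\]
Theorem \ref{JLW} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{obata}]
Let $u=\phi^\kappa$. Since $\int Pu=\Lambda^2\int u>0$, the constant value of
the $Q$-curvature is positive. So a constant multiple of $u$ solves
\eqref{eq}, and Theorem \ref{main} applies. The forms given by \eqref{bubble}
are pullbacks of $\theta_0$, hence Einstein.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sobolev}]
Let $\mathcal Y=\inf\int uPu/\|u\|_q^2$. Constants give
$\mathcal Y\le\Lambda^2|M|^{2/(n+1)}$. We use the theorem of Frank and Lieb
\cite{FL} in its Sobolev form: on the sphere, and on the Heisenberg group,
the corresponding infimum is
\[
\mathcal Y_0=\Lambda^2|\mathbb S^{2n+1}|^{2/(n+1)} .
\]
This proves the corollary for the sphere. A torsion-free structure whose
metric $g_\theta$ is round is the standard one \cite[Section 3]{W1}. So in
all other cases Bishop's theorem gives $|M|<|\mathbb S^{2n+1}|$, and
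$\mathcal Y<\mathcal Y_0$.

The usual argument now produces a minimizer. By \eqref{spec},
$\|Tu\|_2\le\frac2n\|\mathcal Lu\|_2$. Hence $(\int uPu)^{1/2}$ is equivalent
to the second order Folland--Stein norm \cite{FS}, and $\mathcal Y>0$. In a
suitable Darboux chart, $T$ and the volume form are those of the Heisenberg
group, and so is the principal part of $\mathcal L$ at the center. A fine
partition of unity and interpolation of the lower order terms therefore give,
for every $\eps>0$,
\[
(1-\eps)\mathcal Y_0\|u\|_q^2\le\int uPu+C(\eps,M)\|u\|_2^2 .
\]
Let $u$ be a weak limit of a minimizing sequence normalized in $L^q$, and put
$t=\|u\|_q^q$. The convergence is strong in $L^2$, so the Brezis--Lieb lemma
gives
\[
\mathcal Y\ge\mathcal Yt^{2/q}+\mathcal Y_0(1-t)^{2/q}.
\]
Thus $t=1$, $u$ is a minimizer, and $Pu=\mathcal Y|u|^{q-2}u$.

Consider any minimizer $u$ with $\|u\|_q=1$. By \cite{FS}, $L_\pm$ have
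parametrices of type $2$. Hence $P^{-1}$ maps $L^r$ to $L^{r^*}$ when $r>1$
and $1/r^*=1/r-2/(n+1)>0$. By Theorem \ref{mp} it preserves positivity. So
$v=P^{-1}|Pu|\ge|u|$, and
\[
\mathcal Y\|v\|_q^2\le\int vPv=\mathcal Y\int v|u|^{q-1}\le\mathcal Y\|v\|_q .
\]
It follows that $v=|u|$ and $v=\mathcal YP^{-1}(v^{q-2}v)$. Split
$v^{q-2}\in L^{(n+1)/2}$ into a bounded part and a small part. The mapping
property then gives $v\in L^r$ for all $r<\infty$, so $v$ is H\"older
continuous. Theorem \ref{mp} and approximation give $\mathcal Lv\ge0$, hence
$v>0$. Subelliptic regularity shows that $v$ is smooth. By Theorem \ref{main}
it is constant. Since $u=\pm v$ and $u$ lies in the Folland--Stein space, $u$
is constant too.
\end{proof}

\section{Appendix}

We prove Lemma \ref{formulas}. Write $\dv Y=Y_{\alpha,\bar\alpha}$. When the
torsion vanishes, the commutation rules \cite[Lemma 2.3]{Lee} are
\begin{gather*}
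f_{\alpha\beta}=f_{\beta\alpha},\qquad
f_{\alpha\bar\beta}-f_{\bar\beta\alpha}=i\delta_{\alpha\beta}f_0,\qquad
f_{0\alpha}=f_{\alpha0},\\
f_{\bar\beta\alpha\gamma}=f_{\bar\beta\gamma\alpha},\qquad
f_{\alpha\beta\bar\beta}=f_{\beta\bar\beta\alpha}+if_{0\alpha}
+R_{\alpha\bar\beta}f_\beta .
\end{gather*}
In particular
$f_{\bar\beta\alpha}=E_{\alpha\bar\beta}+(1-g/2)\delta_{\alpha\beta}$ and
$\dv a=n(1-\bar g/2)$. We use $1+|a|^2=K-\rho$ throughout.

\medskip\noindent\emph{Proof of \eqref{dK} and \eqref{da}.}
We have $\partial|a|^2=d+e+(|a|^2+1-g/2)a$. Adding $\partial\rho=X+\rho a$
gives $\partial K=A+(K-g/2)a=A+\frac12y$. The formula for $\partial\Phi$ is
the definition of $U$. Formula \eqref{da} follows from the value of $\dv a$.

\medskip\noindent\emph{Proof of \eqref{de} and \eqref{im}.}
From $f_{\bar\beta\alpha\beta}=(\Box f)_\alpha=-\frac n2g_\alpha$ we get
$E_{\alpha\bar\beta,\beta}=-\frac{n-1}2g_\alpha$. Hence
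\[
\dv e=|E|^2-\tfrac{n-1}2\langle a,\partial g\rangle .
\]
Now $\partial g=X+U+2e$ and $\langle e,a\rangle$ is real, which gives
\eqref{de}. Since $\Box$ and $\overline\Box$ commute,
$\dv\partial g=-\frac2n\overline\Box\Box f$ is real. Therefore
\[
\im\delta(\partial g)=(n-1)\im\langle X+U,a\rangle=2\im\delta e,
\]
which is \eqref{im}.

\medskip\noindent\emph{Proof of \eqref{dd}.}
The last commutation rule and \eqref{dK} give
\begin{align*}
D_{\alpha\beta,\bar\beta}
&=-\tfrac n2(\partial\bar g)_\alpha+i\Phi_\alpha+R_{\alpha\bar\beta}f_\beta
-e_\alpha-(n+1)\big(1-\tfrac{\bar g}2\big)a_\alpha\\
&=\tfrac{n+2}2U_\alpha-\tfrac n2X_\alpha-(n+1)d_\alpha
+R_{\alpha\bar\beta}f_\beta-(n+1)a_\alpha .
\end{align*}
Insert this in
$\delta d=D_{\alpha\beta,\bar\beta}f_{\bar\alpha}+|D|^2+n\langle d,a\rangle$.

\medskip\noindent\emph{Proof of \eqref{Lu}.}
We have
\[
L_+=-\tfrac1n\big((\kappa+1)\Box+\kappa\overline\Box\big)+\kappa(\kappa+1),
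\qquad
u^{-1}\Box u=n\kappa\big(1-\tfrac g2\big)+\kappa^2|a|^2 .
\]
Hence $u^{-1}L_+u=\kappa(\kappa\rho+g/2)$.

\medskip\noindent\emph{Proof of \eqref{Q}.}
Let $G=g+(n-1)\rho$. Then $Pu=\frac\kappa2L_-(uG)$ and
$L_-u=\frac\kappa2\bar Gu$. Expand $L_-(uG)$ and take real parts. Since
$4n\Lambda^2/\kappa=2c_n$, equation \eqref{eq} becomes
\begin{equation}\label{expand}
\re\dv\big[(n+1)\partial G+(n-1)\partial\bar G\big]
+n(n-1)\,a\cdot(\partial G+\partial\bar G)=n\kappa|G|^2-2c_n\phi^2 .
\end{equation}
With $Y_1=nX+U+2e$ and $Y_2=nX-U+2d$ we have
\begin{gather*}
\partial G=Y_1+(n-1)\rho a,\qquad \partial\bar G=Y_2+\bar Ga,\\
\dv(\rho a)=\langle a,X\rangle+\rho|a|^2+n\rho\big(1-\tfrac{\bar g}2\big),\\
\dv(\bar Ga)=\langle a,Y_1\rangle+(n-1)\rho|a|^2
+n\bar G\big(1-\tfrac{\bar g}2\big).
\end{gather*}
The terms on the left of \eqref{expand} which involve $X$, $Y_1$ or $Y_2$ add
up to
\[
\re\delta\big[(n+1)Y_1+(n-1)Y_2\big]+(n-1)\,a\cdot\big[(n+1)X+Y_2\big].
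\]
The first bracket equals $2V+2(n+1)e+2(n-1)d$. By \eqref{de} and \eqref{dd},
the whole expression is therefore $2\re\delta V+2S$. The remaining terms add
up to
\[
n(n-1)\Big\{(n+1)\rho\big(\tfrac K2-\rho\big)
+\re\big[G\big(\tfrac{\bar g}2-\rho\big)\big]\Big\}
=n\kappa|G|^2-2c_n\rho^2,
\]
where we used $\bar g/2-\rho=\frac12(\bar G-(n+1)\rho)$. Thus
$\re\delta V+S=c_n(\rho^2-\phi^2)$. \qed

\end{document}
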